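# Sub-Riemannian geodesics need not be differentiable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Carnot group in which every closed nowhere dense subset of $[0,1]$ is the set where some arclength-parametrized length minimizer fails to be $C^1$. These minimizers can fail to have a one-sided derivative at uncountably many points. This answers the $C^1$ regularity problem and the differentiability problem for sub-Riemannian geodesics in the negative. It also shows that Sussmann's theorem on analyticity on an open dense set is sharp. The same singularities occur in smooth structures of rank two.

## 1. Introduction

In this paper a *geodesic* is a length-minimizing horizontal curve parametrized by arclength. The regularity of geodesics is one of the basic problems of sub-Riemannian geometry [Mo, Problem 10.1].

The known positive results point towards $C^1$ regularity. Geodesics have no corners (Hakavuori–Le Donne [HL1]). At every point one of their blow-ups is a line (Monti–Pigati–Vittone [MPV]; see also [HL2]). Their derivatives are $L^p$-Hölder [LZ]. They are $C^1$ in rank two and step at most four [BCJPS], and in analytic structures of dimension three [BFPR]. In any real-analytic structure, every geodesic is analytic on an open dense set of times (Sussmann [Su]; see also [BPR, Theorem A.1]).

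On the negative side, Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo [C+] found a geodesic that is $C^2$ but not $C^3$ at an endpoint. Socionovo [So] showed that the analogous curves of class $C^1\setminus C^2$ are not minimizing, and raised the question of $C^2$ or $C^1$ regularity in general. Rossi, Schiavoni Piazza and Socionovo [RSS] obtained interior singularities, also in Carnot groups. The least regular examples so far are due to Cavallucci, Le Donne and Nicolussi Golo [CLN]. They construct a geodesic that is exactly $C^{1,1/2}$, and announce examples with arbitrarily small positive Hölder exponents at finitely many points. All these curves are $C^1$, and both [RSS] and [CLN] record $C^1$ regularity as open.

For $\gamma$ defined on $[0,1]$, let $\operatorname{Sing}(\gamma)$ be the set of times having no neighbourhood in $[0,1]$ on which $\gamma$ is $C^1$.

**Theorem A.** *There is a sub-Riemannian Carnot group $\mathbb G$ with the following property. For every closed nowhere dense set $S\subset[0,1]$ there is a geodesic $\gamma:[0,1]\to\mathbb G$ such that*

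1. *$\operatorname{Sing}(\gamma)=S$;*
2. *at every point of a dense $G_\delta$ subset of $S\setminus\{1\}$, the curve $\gamma$ has no right derivative.*

Taking $S=\{1/2\}$ gives a geodesic that is not differentiable at an interior point. Its blow-up there is not unique, by [HL2, Remark 1.2]. Taking a fat Cantor set gives a singular set of measure arbitrarily close to $1$. Together with Sussmann's theorem we obtain a complete description.

**Corollary.** *A subset of $[0,1]$ is the singular set of a geodesic in some real-analytic sub-Riemannian manifold if and only if it is closed and nowhere dense.*

The preprint [AB] asserts that the singular set is at most countable in the real-analytic case. Theorem A gives counterexamples to that assertion.

**Theorem B.** *There is an integer $n$ such that, for every closed nowhere dense $S\subset[0,1]$, some $C^\infty$ bracket-generating sub-Riemannian structure of rank two on $\mathbb R^n$ has a geodesic satisfying 1 and 2.*

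The rank and step of $\mathbb G$ are very large, and we do not optimize them. Whether geodesics in Carnot groups of rank two are $C^1$ is not decided here.

**Idea of the proof.** Our geodesics are graphs of small slope over a horizontal coordinate $y$. They contain *spikes*, which are dilated copies of one bump. The slope of a spike does not depend on its size, so accumulating spikes destroy $C^1$ regularity.

A single spike is minimizing once finitely many of its moments are prescribed. To prescribe the moments of infinitely many spikes separately, we follow each spike by a *gate*: a much wider and flatter bump in other coordinates, during which the accumulated moments are checked and reset. All the rules are polynomial equations $R=0$, enforced by one coordinate $\int|R|^2dy$.

A competitor can break the rules only by moving backwards in $y$. Doing so for a time $r$ costs length of order $r$, and allows only $|R|\lesssim r^{N-1}$, where $N$ is large. We show that such a violation saves less than it costs.

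Squared constraints go back to Liu–Sussmann [LS] and are used in [C+, So, RSS, CLN]. Calibrations depending on the competitor appear in [CLN], which also announces the use of iterated primitives of a constraint. Polynomial differential equations solved by arbitrary concatenations of bumps are in the spirit of Rubel [Ru].

## 2. Almost monotone curves

Fix the integers
$$k=100,\qquad K=500,\qquad \nu=5K(k+2),\qquad N=100\nu,\qquad M=4N .$$
The constants $c,C>0$ and those in $O(\cdot)$ depend only on these integers and, within a lemma, on the constants in its hypotheses. They never depend on the parameter $\varepsilon>0$, which we require to be small finitely many times.

Let $J$ be a compact interval and $y:J\to\mathbb R$ a $1$-Lipschitz function. Write $dy=\dot y\,ds$; this is a signed measure. The *bad set* is $B=\{\dot y<1/2\}$. If $|B|\le r$, then for $s\le s'$ and bounded $F\ge0$,
$$y(s')-y(s)\ge\max\Big\{-r,\ \frac{s'-s-3r}2\Big\},\tag{1}$$
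$$\int_JF\,ds\le2\int_JF\,dy+3r\sup_JF.\tag{2}$$
These follow from $\dot y\ge-\mathbf 1_B$ and $1\le 2\dot y+3\cdot\mathbf 1_B$.

Write $DF=G$ if $\dot F=G\dot y$ almost everywhere. A *chain of order $j$* is a sequence $F_0,\dots,F_j$ of Lipschitz functions, possibly vector-valued, with $DF_i=F_{i+1}$ for $i<j$. For smooth $\Phi$, integration by parts gives
$$\int_J\Phi(y)\,dF_j=\sum_{i=0}^j(-1)^i\big[\Phi^{(i)}(y)F_{j-i}\big]_{\partial J}+(-1)^{j+1}\int_J\Phi^{(j+1)}(y)F_0\,dy.\tag{3}$$

**Lemma 1.** *For every $j\ge0$ there is $C_j$ with the following property. Let $r>0$, $|B|\le r$ and $C_jr\le\ell\le|J|$. Let $F_0,\dots,F_j$ be a chain with $\int_J|F_0|^2dy\le\Theta$, where $\Theta\ge0$. Suppose that $F_j$ oscillates by at most $\omega$ on intervals of length $\ell$. Then*
$$\ell^i\sup_J|F_i|\le C_j\big(\sqrt{\Theta/\ell}+\ell^j\omega\big),\qquad 0\le i\le j .$$

*Proof.* Let $I\subset J$ have length $\ell\ge6r$. By (1), the interval $y(I)$ has length between $\ell/4$ and $\ell$. Fix $s_0\in I$, and let $\Pi$ be the polynomial of degree at most $j$ with $\Pi^{(i)}(y(s_0))=F_i(s_0)$ for all $i$. Repeated integration gives $|F_i-\Pi^{(i)}(y)|\le\ell^{j-i}\omega$ on $I$. By equivalence of norms on polynomials,
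$$\ell^{2i}\sup_{y(I)}|\Pi^{(i)}|^2\le\frac C\ell\int_{y(I)}|\Pi|^2\le\frac C\ell\int_I|\Pi(y)|^2ds,$$
with $C$ depending on $j$. Using (2) and varying $I$, we obtain
$$\ell^{2i}\sup_J|F_i|^2\le C\Big(\frac\Theta\ell+\frac r\ell\sup_J|F_0|^2+\ell^{2j}\omega^2\Big).$$
For $i=0$ and $\ell/r$ large, the middle term is absorbed by the left side. The other cases follow. ∎

### Standing assumptions

A *competitor* is a Lipschitz curve $(y,\xi)$ on $[0,T]$, with $\xi$ vector-valued, that starts at the origin and satisfies
$$\dot y^2+\varepsilon^2|\dot\xi|^2=1,\qquad \tfrac12\le T\le1,\qquad \mathcal E([0,T])\le\varepsilon^2 .$$
Here $\mathcal E(J)=\int_J(1-\dot y)\,ds$ is the *excess*. We have
$$\mathcal E(J)\ge\tfrac12|B\cap J|,\qquad \mathcal E(J)\ge\tfrac12\varepsilon^2\int_J|\dot\xi|^2ds.\tag{4}$$
Hence $|B|\le2\varepsilon^2$ and $\int_0^T|\dot\xi|^2ds\le2$. Let $x$ be the first component of $\xi$, and let $z_0,\dots,z_k=x$ be the chain with zero initial values. All $z_i$ are $O(1)$.

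Let $r$ be any positive number with $|B|\le r\le2\varepsilon^2$, and put
$$\rho=r^{5/4},\qquad h=r^{1/200},\qquad \eta=h^M=r^{2\nu},\qquad \delta=r^{N-1}\le\eta^{49}.$$

**Lemma 2.** *Let $\kappa(y)$ be a continuous vector function with $\varepsilon|\kappa|\le1/2$. Put $\Lambda=\sqrt{1+\varepsilon^2|\kappa|^2}$ and $\sigma=\kappa/\Lambda$. Then*
$$\mathcal E(J)\ge\frac{|B\cap J|}{32}+\int_J(\Lambda-1)\,dy+\varepsilon^2\int_J\sigma\cdot(d\xi-\kappa\,dy).$$

*Proof.* The unit vectors $\mathbf u=(1,\varepsilon\kappa)/\Lambda$ and $\mathbf v=(\dot y,\varepsilon\dot\xi)$ satisfy $\mathbf u\cdot\mathbf v=\Lambda\dot y+\varepsilon^2\sigma\cdot(\dot\xi-\kappa\dot y)$. Since $1/\Lambda\ge3/4$, we have $1-\mathbf u\cdot\mathbf v=\frac12|\mathbf u-\mathbf v|^2\ge\mathbf 1_B/32$. Integrate. ∎

## 3. Spikes

Let $b(t)=\cos^Kt$ for $|t|\le\pi/2$, and $b(t)=0$ otherwise. A *spike of size $a>0$* is a graph
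$$z_i=a^{k+1-i}\,b^{(i)}\big((y-y_0)/a\big),\qquad 0\le i\le k,\quad |y-y_0|\le\pi a/2,$$
with the other components of $\xi$ constant. Its excess is $\varepsilon^2e_\varepsilon a$, where
$$e_\varepsilon=\varepsilon^{-2}\int\Big(\sqrt{1+\varepsilon^2(b^{(k+1)})^2}-1\Big)dt\ \le\ E:=\frac12\int(b^{(k+1)})^2dt .$$

Let $\mathcal M$ be the set of monomials $\mu=z_0^{n_0}z_1^{n_1}z_2^{n_2}$ with $2\le\deg\mu\le4K$. Put
$$d_\mu=1+\sum_in_i(k+1-i),\qquad m_\mu=\int\mu(b,b',b'')\,dt .$$
Along a spike of size $a$ we have $\int\mu\,dy=m_\mu a^{d_\mu}$. Also $2k-1\le d_\mu\le(k+2)\deg\mu\le4\nu/5$, so $r^\nu\le\rho^{d_\mu}$.

The next lemma says that a competitor with the moments of a spike must pay for a spike.

**Lemma 3.** *Let $J\subset[0,T]$ be an interval with $|J|\ge r^{1/2}$. Let $a>0$ and $\beta=|B\cap J|$. Suppose that $z_0=O(\rho^{k+1})$ at both ends of $J$, and that*
$$\int_J\mu\,dy=m_\mu a^{d_\mu}+O(\rho^{d_\mu})\qquad(\mu\in\mathcal M).$$
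*Then $\mathcal E(J)\ge\varepsilon^2e_\varepsilon a+\beta/32-C\varepsilon^2(\beta+\rho)$.*

*Proof.* Put $\tau=(\beta+\rho)/a$, and let $\tau_0$ be a small constant. If $\tau\ge\tau_0$, or if $\int_J\dot x^2ds\ge4Ea$, the conclusion follows from (4). Assume that neither holds.

Divide $s,y,\xi$ by $a$ and $z_i$ by $a^{k+1-i}$, keeping the same names. Now the bad set in $J$ has measure at most $\tau$, and $z_0=O(\tau^{k+1})$ at the ends of $J$. Moreover,
$$\int_J\dot x^2ds\le4E,\qquad \frac{\tau}{|J|}\le2r^{1/2},\qquad \int_J\mu\,dy=m_\mu+O(\tau^{2k-1}).\tag{5}$$

*Step 1: bounds.* Put $\ell=\min\{1,|J|\}$, so that $\tau/\ell$ is small. Lemma 1 and the moment of $z_0^2$ give $|z_i|\le C\ell^{-i-1/2}$. If $|J|<1$, then Cauchy–Schwarz, (2) and (5) give
$$c\le\Big(\int_Jz_0^2\,dy\Big)^2\le\ell\int_Jz_0^4\,ds\le C(\ell+\tau/\ell).$$
Thus $\ell$ is bounded below in all cases. Hence all $z_i$ are $O(1)$, and $\int_Jz_0^2\,ds=O(1)$ by (2). Next,
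$$c\le\int_Jz_0^3\,dy\le\max_J(z_0)_+\int_Jz_0^2\,ds+C\tau .$$
So there is $s_*\in J$ at which $z_0$ is at least a fixed positive constant.

*Step 2: the shape.* The polynomials
$$P=z_0z_2-(1-\tfrac1K)z_1^2+Kz_0^2,\qquad Q=(z_0^2+z_1^2/K^2)^K-z_0^{2K-2}$$
vanish at $(b,b',b'')$. Since $P^2+Q^2$ is a linear combination of elements of $\mathcal M$, (5) gives $\int_J(P^2+Q^2)\,dy=O(\tau^{2k-1})$. The pair $(P,Q)$ begins a bounded chain of order $k-2$. Lemma 1, with $\ell$ a constant multiple of $\tau$, gives $P,Q=O(\tau^{98})$.

Let $J'$ be the component of $\{z_0\ge\tau^2\}$ containing $s_*$. At both its ends $z_0=\tau^2$. On $J'$ put $\zeta=z_0^{1/K}-\mathrm iD(z_0^{1/K})$. Direct computation gives
$$D\zeta=\mathrm i\zeta-\tfrac{\mathrm i}Kz_0^{1/K-2}P=\mathrm i\zeta+O(\tau^{94}),\qquad Q=z_0^{2K-2}\big(|\zeta|^{2K}-1\big).$$
In particular $|\zeta(s_*)|=1+O(\tau^{98})$. Choose $y_0$ so that $t=y-y_0$ equals $\arg\zeta\in(-\pi/2,\pi/2)$ at $s_*$. Integrating $D(e^{-\mathrm it}\zeta)$ yields
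$$z_0^{1/K}=\cos t+O(\tau^{94})\tag{6}$$
for $s\in J'$ with $|s-s_*|\le10$. The left side is at least $\tau^{2/K}$, so $|t|<\pi/2$ at these times. By (1) they satisfy $|s-s_*|\le2\pi+3\tau<10$. Therefore (6) holds on all of $J'$, and $z_0=b(t)+O(\tau)$ there.

At the ends of $J'$, (6) gives $\pi/2-|t|=O(\tau^{2/K})$. Now $\cos t(s_*)\ge c$, and $t$ cannot decrease by more than $\tau$. So $t$ is near $-\pi/2$ at the left end and near $\pi/2$ at the right end.

*Step 3: calibration.* Apply Lemma 2, which is scale invariant, on $J'$ with $\kappa=(b^{(k+1)}(t),0,\dots,0)$. We have $\int_{J'}(\Lambda-1)\,dy=\varepsilon^2(e_\varepsilon+O(\tau))$.

For the last integral in Lemma 2, apply (3) to the bounded chain $z_i-b^{(i)}(t)$, whose first term is $O(\tau)$. The function $\sigma$ has bounded derivatives on $[-\pi/2,\pi/2]$ and vanishes to order $K-k-1$ at $\pm\pi/2$. So the boundary terms are $O(\tau^{2(K-2k-1)/K})=O(\tau)$, and the whole integral is $O(\tau)$.

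Use (4) on $J\setminus J'$ and scale back. ∎

We say that $[s,s']$ *crosses* $[\alpha,\alpha']$ if $y(s)=\alpha$, $y(s')=\alpha'$ and $y([s,s'])=[\alpha,\alpha']$. A *cutoff* for an interval of length $\ell$ is a smooth $\chi:\mathbb R\to[0,1]$ that is supported in its interior, equals $1$ on its middle half, and satisfies $\chi^{(j)}=O(\ell^{-j})$.

The next lemma turns a bound on $N$-fold primitives into a pointwise bound at a well-chosen time. It is important that the resulting scale $\rho$ is much smaller than $r$.

**Lemma 4.** *Let $J$ cross an interval of length at least $h/3$. Suppose that for each $\mu\in\mathcal M$ we have, on $J$, a Lipschitz function $\tilde u_\mu$ and a chain $W_\mu^{(0)},\dots,W_\mu^{(N)}$ with*
$$D\tilde u_\mu=\mu+O(\eta),\qquad W_\mu^{(0)}=O(\delta),\qquad \tilde u_\mu=\Psi(y)W_\mu^{(N)}+O(\eta),$$
*where $\Psi$ is smooth and $\Psi^{(j)}=O(\eta^{-1}h^{-j})$ for $j\le N$. Then there is a time in $J$ at which $z_0=O(\rho^{k+1})$ and $\tilde u_\mu=O(\rho^{d_\mu})$ for all $\mu$.*

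*Proof.* Let $I\subset J$ be an interval. Let $\chi$ vanish near the values of $y$ at the ends of $I$, with $\chi^{(j)}=O(r^{-j/2})$ for all $j$. By (3),
$$\int_I\chi(y)\tilde u_\mu\,dy=O(\eta^{-1}r^{-N/2}\delta+\eta)=O(\eta).\tag{7}$$
Apply this with $\mu=z_0^2$ and with $r^{1/2}(\chi^2)'$ in place of $\chi$, and integrate by parts. We obtain
$$\int_I(\chi z_0)^2dy=O(\eta r^{-1/2})=O(r^\nu).\tag{8}$$

First take $I=J$, and let $\chi$ be a cutoff for $y(J)$. Then $D^k(\chi z_0)=O(h^{-k})=O(r^{-1/2})$. Apply Lemma 1 to $\chi z_0$, using (8), with $\ell$ a constant multiple of $r$. On an interval $J_1\subset J$ crossing the middle half of $y(J)$, this gives
$$z_i=O(r^{k-i-1/2}).\tag{9}$$

Since $|J_1|\ge h/6$, some interval $I\subset J_1$ of length $r^{1/2}$ has $|B\cap I|\le12r^{3/2}/h\le r^{4/3}$. By (1), $y$ increases by at least $r^{1/2}/4$ between the ends of $I$. Let $\chi$ be a cutoff for the interval between these two values. By (9) and $z_k=O(1)$, we now have $D^k(\chi z_0)=O(1)$ on $I$. Apply Lemma 1 on $I$, with $r^{4/3}$ in place of $r$ and $\ell$ a constant multiple of $r^{4/3}$. On an interval $I'\subset I$ crossing the middle half, we get
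$$|z_0|+|z_1|+|z_2|=O(r^{4(k-2)/3})=O(\rho^{k+2}).$$

Thus $\tilde u_\mu$ oscillates by $O(\rho^{d_\mu})$ on $I'$. Finally let $\chi$ be a cutoff for $y(I')$, so that $\int_{I'}\chi\,dy\ge r^{1/2}/16$. For any $s\in I'$, (7) gives
$$\tilde u_\mu(s)\int_{I'}\chi\,dy=O(\eta+r^{1/2}\rho^{d_\mu}).$$
Hence $\tilde u_\mu(s)=O(\rho^{d_\mu})$. ∎

## 4. The polynomial structure

### Gate profiles

Put $A=2(4M+2)\nu$. For real $\lambda,t$ define
$$v=\lambda^4-t^2,\qquad a(\lambda)=\lambda^{4M+2},\qquad \varphi_{ij}(\lambda,t)=(v_+)^M\lambda^it^j\quad(i,j\ge0,\ i+j\le A).$$
The vector $\varphi=(\varphi_{ij})$ is of class $C^{M-1}$, and $\int\varphi_{00}\,dt=c_Ma(\lambda)$ with $c_M>0$.

Let $f=(f_{ij})$ be variables with the same indices, and write $g=f_{00}$. For a polynomial $\Pi=\sum\pi_{ij}\lambda^it^j$ of degree at most $A$, let $[\Pi]=\sum\pi_{ij}f_{ij}$. At $f=\varphi$ we have $[\Pi]=g\Pi$. We need three constructions.

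**(a)** For $\mu\in\mathcal M$ put
$$H_\mu(f)=\big[c_M^{-1}m_\mu a(\lambda)^{d_\mu-1}\big],\qquad U_\mu(\lambda,t)=c_M^{-1}m_\mu a(\lambda)^{d_\mu-1}\int_t^{\lambda^2}(\lambda^4-t'^2)^Mdt' .$$
The polynomials in $(\lambda,t)$ occurring here have degree at most $A/2$. On $|t|\le\lambda^2$ we have $\partial_tU_\mu=-H_\mu(\varphi)$, and $U_\mu$ goes from $m_\mu a(\lambda)^{d_\mu}$ to $0$.

**(b)** There is a cubic form $G(f)$ with
$$G(\varphi)=\tfrac12\varphi_{00}^2\,|\partial_t^{N+1}\varphi|^2 .$$
Indeed, on $\{v>0\}$ the function $|\partial_t^{N+1}\varphi|^2$ is a polynomial of degree at most $2(4M+A)\le3A$. It is divisible by $v^{2(M-N-1)}$, hence by $v^M$. So the right side is $v^{3M}$ times a polynomial of degree at most $3A$. Each monomial of that polynomial is a product of three monomials of degree at most $A$.

**(c)** Put $e(\lambda)=\frac12\int|\partial_t^{N+1}\varphi|^2dt$. Substituting $t=\lambda^2t'$ shows that $e$ is a polynomial all of whose exponents are at least $8M-4N-2\ge4M+2$. Also, $\int\varphi_{00}^n\varphi_{i0}\,dt$ is a positive multiple of $\lambda^{4M(n+1)+2+i}$. Hence there is a linear combination $H(f)$ of a fixed finite set of monomials $g^nf_{i0}$, with $n\ge0$ and $i<4M$, such that
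$$\int H(\varphi)\,dt=e(\lambda)+e_\varepsilon a(\lambda).\tag{10}$$
Its coefficients are $O(1)$.

### The distribution

Consider the Euclidean space with coordinates
$$y;\quad z_0,\dots,z_k=x;\quad f=f^{(0)},\dots,f^{(N)};\quad q;\quad u_\mu;\quad p^{(0)},\dots,p^{(N)}=p;\quad W_\mu^{(0)},\dots,W_\mu^{(N-1)};\quad w_1,w_2 .$$
Here $\mu$ ranges over $\mathcal M$, and each $f^{(i)}$ is a vector indexed like $\varphi$. Put
$$\xi=(x,f^{(N)},q),\qquad W_\mu^{(N)}=gu_\mu-[U_\mu].$$
Let $R$ be the vector with the following components:

- (R1) $f_{ij}f_{i'j'}-gf_{i+i',j+j'}$, for $i+j+i'+j'\le A$;
- (R2) $g^2-[v^M]$;
- (R3) $gf^{(1)}_{10}-f^{(1)}_{00}f_{10}$ and $gf^{(1)}_{01}-f^{(1)}_{00}f_{01}-g^2$;
- (R4) $p^{(0)}$ and all $W_\mu^{(0)}$.

The distribution is defined by
$$
\begin{gathered}
dz_i=z_{i+1}\,dy\quad(i<k),\qquad df^{(i)}=f^{(i+1)}dy\quad(i<N),\\
du_\mu=(\mu-H_\mu)\,dy,\qquad dp=g^2dq-\varepsilon G\,dy,\\
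dp^{(i)}=p^{(i+1)}dy,\qquad dW_\mu^{(i)}=W_\mu^{(i+1)}dy\quad(i<N),\\
dw_1=H\,dy,\qquad dw_2=|R|^2dy .
\end{gathered}\tag{11}
$$
The metric is $dy^2+\varepsilon^2|d\xi|^2$. The system is triangular: starting from $(y,\xi)$, each remaining coordinate is obtained by integrating a polynomial one-form in earlier coordinates. We will not need this distribution to be bracket-generating.

### Trains

A *gate* with parameter $\lambda\in(0,1]$ is a graph over $|t|\le\lambda^2$, where $t=y-y_0$, on which
$$x=0,\qquad f^{(i)}=\partial_t^i\varphi(\lambda,t),\qquad \frac{dq}{dy}=\frac\varepsilon2|\partial_t^{N+1}\varphi|^2 .$$
Its slope $\kappa=d\xi/dy$ satisfies
$$\kappa=\Big(0,\ \partial_t^{N+1}\varphi,\ \frac\varepsilon2|\partial_t^{N+1}\varphi|^2\Big),\qquad \sqrt{1+\varepsilon^2|\kappa|^2}=1+\frac{\varepsilon^2}2|\partial_t^{N+1}\varphi|^2.\tag{12}$$
So its excess is exactly $\varepsilon^2e(\lambda)$. The coordinate $q$ is there to make this excess a polynomial in $\lambda$.

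A *block* is a spike of size $a(\lambda)$ followed immediately by a gate with parameter $\lambda$. Its slope is continuous, is $O(1)$, and vanishes at both ends.

A *train* is a unit-speed horizontal curve on $[0,1]$, starting at the origin, whose control $(\dot y,\dot\xi)$ is as follows. On each of at most countably many disjoint closed intervals it is the control of a block, with parameter $\lambda_n$. Elsewhere it is $(1,0)$. We require
$$\sum_n\big(e(\lambda_n)+Ea(\lambda_n)\big)\le1.\tag{13}$$

For small $\varepsilon$ a train has $\dot y\ge1/2$. Integrating (11) in triangular order gives the following facts.

- Each of $z_i,f^{(i)},u_\mu$ has zero increment on every block and vanishes outside the blocks.
- On each gate $u_\mu=U_\mu$, and off the gates $f=0$. Hence $W_\mu^{(N)}\equiv0$.
- By (b), $p\equiv0$.
- The equations (R1)–(R3) hold on gates and where $f=0$.

Therefore $R\equiv0$ and $w_2\equiv0$. By (10) and (13),
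$$1-y(1)=\varepsilon^2w_1(1)\le\varepsilon^2,\qquad g(1)=w_2(1)=0.\tag{14}$$

## 5. Trains are minimizing

**Proposition 5.** *Let $\varepsilon$ be small enough. Lift a competitor to a solution of (11) starting at the origin. If $g(T)=w_2(T)=0$, then*
$$T\ge y(T)+\varepsilon^2w_1(T).$$
*Consequently every train is length-minimizing.*

The consequence follows from (14). A unit-speed horizontal curve with the endpoints of a train and length $T\le1$ has $T\ge y(T)\ge1-\varepsilon^2$. It is therefore the lift of a competitor, and the inequality gives $T\ge1$.

*Proof.* Since $\int|\dot\xi|\,ds\le\sqrt2$ and the system is triangular, all coordinates are $O(1)$. The vector $R$ involves only $f^{(0)},f^{(1)},p^{(0)}$ and the $W_\mu^{(0)}$, so it begins a bounded chain of order $N-1$. Since $\int_0^T|R|^2dy=0$, Lemma 1 gives
$$R=O(\delta)\quad\text{on }[0,T].\tag{15}$$

**Step 1: recognizing gates.** Call $J=[s',s'']$ *active* if it is the closure of a component of $\{|g|>\eta\}$ and $|g|\ge10^M\eta$ somewhere on it. Since $g(0)=g(T)=0$, we have $|g|=\eta$ at $s'$ and $s''$.

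On an active interval put $\theta_{ij}=f_{ij}/g=O(\eta^{-1})$. By (R3), $D\theta_{10}$ and $D\theta_{01}-1$ are $O(\delta\eta^{-2})$. So there are real constants $\lambda,y_0$ such that, with $t=y-y_0$,
$$\theta_{10}=\lambda+O(\delta\eta^{-2}),\qquad \theta_{01}=t+O(\delta\eta^{-2}).$$
By (R1),
$$\theta_{i+1,j}=\lambda\theta_{ij}+O(\delta\eta^{-3}),\qquad \theta_{i,j+1}=t\theta_{ij}+O(\delta\eta^{-3}).$$
With $m=\max\{1,|\lambda|,|t|\}$, induction gives $\theta_{ij}=\lambda^it^j+O(\delta\eta^{-3}m^A)$. The indices $(A,0)$ and $(0,A)$ give $m^A\le C\eta^{-1}+C\delta\eta^{-3}m^A$. Hence $m^A=O(\eta^{-1})$, and in particular $t=O(1/h)$. Now (R2) gives $g=v^M+O(\delta\eta^{-4})$, so
$$f_{ij}=v^M\lambda^it^j+O(\delta\eta^{-5})=v^M\lambda^it^j+O(\eta^{10})\quad\text{on }J.\tag{16}$$

It follows that $v\ne0$ on $J$, that $|v|\le3h/2$ at $s'$ and $s''$, and that $|v|\ge9h$ at some $s_*\in J$. Let $t',t_*,t''$ be the values of $t$ at $s',s_*,s''$. By (1), $t'-r\le t_*\le t''+r$. Changing $t$ by at most $r$ changes $v$ by at most $Cr/h<h$. So in fact $t'<t_*<t''$.

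Since $v$ is concave in $t$, we have $v(t_*)\ge-3h/2$, and hence $v(t_*)\ge9h$. Thus $v>0$ on $J$, and (16) reads $f=\varphi+O(\eta^{10})$. Moreover $t'\le-\sqrt{7h}$ and $t''\ge\sqrt{7h}$.

In particular $|J|\ge h$, so there are at most $1/h$ active intervals. Since $t''-t'\le1$, we also have $\lambda^4\le2$, and $|\partial_tv|\le3$ wherever $v\ge0$. The sign of $\lambda$ plays no role below.

**Step 2: reading the moments.** The set $\{t:2h\le v\le3h\}$ consists of two intervals inside $[t',t'']$, each of length at least $h/3$. Choose $J^-,J^+\subset J$ on which $t$ crosses the left one and the right one respectively. By (1), $J^-$ precedes $J^+$.

Put $\tilde u_\mu=u_\mu-m_\mu a(\lambda)^{d_\mu}$ on $J^-$, and $\tilde u_\mu=u_\mu$ on $J^+$. By (a) and (16), on both intervals
$$\tilde u_\mu=u_\mu-U_\mu+O(\eta)=v^{-M}W_\mu^{(N)}+O(\eta),\qquad D\tilde u_\mu=\mu+O(\eta).$$
By (15), Lemma 4 applies with $\Psi=v^{-M}$. It gives times $s^\pm\in J^\pm$ with
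$$z_0(s^\pm)=O(\rho^{k+1}),\qquad u_\mu(s^-)=m_\mu a(\lambda)^{d_\mu}+O(\rho^{d_\mu}),\qquad u_\mu(s^+)=O(\rho^{d_\mu}).\tag{17}$$

Number the active intervals chronologically, with data $\lambda_n,s_n^\pm$, and put $s_0^+=0$. Let
$$I_n=[s_{n-1}^+,s_n^-],\qquad \Gamma_n=[s_n^-,s_n^+].$$
Between the start of the $n$-th active interval and $s_n^-$, the function $v$ increases by at least $h/2$. Hence $|I_n|\ge h/6$.

Outside $\bigcup\Gamma_n$ we have $g=O(\eta)$. Outside the active intervals this holds by definition. On the remaining parts of the active intervals, (1) gives $v\le4h$. By (R1), $f_{i0}^2=gf_{2i,0}+O(\delta)$ for $i\le A/2$. Therefore
$$H,\ H_\mu=O(\eta^{1/2})=O(r^\nu)\quad\text{outside }\textstyle\bigcup\Gamma_n.\tag{18}$$
By (11), (17) and (18),
$$\int_{I_n}\mu\,dy=m_\mu a(\lambda_n)^{d_\mu}+O(\rho^{d_\mu}).$$
Lemma 3 gives
$$\mathcal E(I_n)\ge\varepsilon^2e_\varepsilon a(\lambda_n)+\frac{|B\cap I_n|}{32}-C\varepsilon^2\big(|B\cap I_n|+\rho\big).\tag{19}$$

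**Step 3: the cost of a gate.** We claim that
$$\mathcal E(\Gamma_n)\ge\varepsilon^2e(\lambda_n)+\frac{|B\cap\Gamma_n|}{32}-C\varepsilon^2r^\nu.\tag{20}$$
Apply Lemma 2 on $\Gamma_n$ with $\kappa$ from (12). Where $0\le v\le5h$ we have $\kappa=O(h^{M-N-1})=O(r^\nu)$. Thus
$$\int_{\Gamma_n}(\Lambda-1)\,dy=\varepsilon^2\big(e(\lambda_n)+O(r^\nu)\big).$$
It remains to show that $\int_{\Gamma_n}\sigma\cdot(d\xi-\kappa\,dy)=O(r^\nu)$.

Fix a smooth $\chi$ equal to $0$ on $(-\infty,4]$ and to $1$ on $[5,\infty)$. Replacing $\sigma$ by $\chi(v/h)\sigma=(0,\sigma_f,\sigma_q)$ changes the integral by $O(r^\nu)$. The new function vanishes near the ends of $\Gamma_n$, and its derivatives of order at most $N+1$ are $O(h^{-N-1})=O(\eta^{-1})$.

For the $f$-components, (3) and (16) give
$$\int_{\Gamma_n}\sigma_f\cdot d\big(f^{(N)}-\partial_t^N\varphi\big)=\pm\int_{\Gamma_n}\sigma_f^{(N+1)}\cdot(f-\varphi)\,dy=O(\eta^9).$$
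For the $q$-component, (b), (11) and (16) give
$$\dot p=v^{2M}(\dot q-\kappa_q\dot y)+O\big(\eta^{10}(1+|\dot q|)\big).$$
The function $\Phi=\sigma_qv^{-2M}$ satisfies $\Phi=O(\eta^{-2})$ and $\Phi^{(N+1)}=O(\eta^{-3})$. By (3) and (15),
$$\int_{\Gamma_n}\sigma_q(dq-\kappa_q\,dy)=\int_{\Gamma_n}\Phi\,dp+O(\eta^8)=\pm\int_{\Gamma_n}\Phi^{(N+1)}p^{(0)}dy+O(\eta^8)=O(\eta^8).$$
This proves (20).

**Step 4: summation.** By (10) and (16), $\int_{\Gamma_n}H\,dy=e(\lambda_n)+e_\varepsilon a(\lambda_n)+O(\eta)$. With (18), this gives
$$w_1(T)=\sum_n\big(e(\lambda_n)+e_\varepsilon a(\lambda_n)\big)+O(r^\nu),$$
where the sum may be empty. Add (19) and (20) over all $n$, and use (4) on the rest of $[0,T]$. There are at most $1/h$ indices, and $(\rho+r^\nu)/h\le r$. Hence
$$T-y(T)=\mathcal E([0,T])\ge\varepsilon^2w_1(T)+\frac{|B|}{32}-C\varepsilon^2r.\tag{21}$$
Take $\varepsilon$ so small that $C\varepsilon^2\le1/32$. If $|B|>0$, choose $r=|B|$. If $|B|=0$, let $r\to0$. ∎

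## 6. Proof of Theorem A

Fix $\varepsilon$ as in Proposition 5.

**The group.** Let $X_0,\dots,X_m$ be the orthonormal frame of (11) dual to $(dy,\varepsilon\,d\xi)$. By triangularity we can give the coordinates positive integer weights so that every $X_j$ strictly lowers the weighted degree of polynomials. Let $\mathsf s$ be the largest weight, and let $\mathcal P$ be the finite-dimensional space of polynomials of weighted degree at most $\mathsf s$. Any product of $\mathsf s+1$ of the operators $X_j$ vanishes on $\mathcal P$. So these operators define a representation $\varrho$ on $\mathcal P$ of the free Carnot group $\mathbb G$ of step $\mathsf s$ with $m+1$ orthonormal generators.

Let $\gamma$ in $\mathbb G$ and $\bar\gamma$ in the system (11) have the same control $(\mathsf u_j)$, and start at the identity and at the origin respectively. The linear functionals on $\mathcal P$ given by
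$$\Pi\mapsto\Pi(\bar\gamma(s))\qquad\text{and}\qquad\Pi\mapsto\big(\varrho(\gamma(s))\Pi\big)(0)$$
both solve $\dot L=L\circ\sum_j\mathsf u_jX_j$, with the same initial value. So they coincide. Since $\mathcal P$ contains the coordinates, the endpoint of $\gamma$ determines that of $\bar\gamma$.

Hence the curve $\gamma$ in $\mathbb G$ with the control of a train is a geodesic: a shorter curve with the same endpoints would contradict Proposition 5. The functions $y$ and $\varepsilon\xi$ are the first-layer coordinates of $\gamma$.

**Placing the blocks.** Let $S\subset[0,1]$ be closed and nowhere dense. In each component $(\alpha,\alpha')$ of $(0,1)\setminus S$, place blocks as follows, where $a$ denotes the size of the block's spike.

- If $\alpha\in S$, place a sequence of blocks with $a\to0$, each starting at time $\alpha+a$.
- If $\alpha'\in S$, place a sequence of blocks with $a\to0$, each ending at time $\alpha'-a$.

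The duration of a block tends to $0$ with $\lambda$. So we can choose these countably many blocks one at a time, each so small that they are disjoint, stay in their components, and satisfy (13). Enumerate them, with spike sizes $a_n\to0$. Let $\gamma$ be the resulting geodesic.

**Property 1.** A point outside $S$ has a neighbourhood meeting only finitely many blocks. The control is continuous there, so $\gamma$ is $C^1$ there.

Since $S$ is nowhere dense, every neighbourhood of a point of $S$ contains an endpoint, belonging to $S$, of some component. It therefore contains whole blocks. On every spike $\dot x$ oscillates by the same positive amount. So $\gamma$ is not $C^1$ near any point of $S$.

**Property 2.** Put $b_*=\max|b^{(k)}|>0$, and let $s_n$ be a time in the $n$-th spike with $|x(s_n)|=b_*a_n$. Define the $G_\delta$ set
$$S'=S\cap\bigcap_{j}\bigcup_{n\ge j}(s_n-8a_n,\ s_n).$$
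A spike of size $a$ lasts at most $2\pi a$, and $1+2\pi<8$. So $S'$ contains every left endpoint $\alpha\in S$ of a component. These endpoints are dense in $S\setminus\{1\}$.

Let $s\in S'$. Then $x(s)=0$, and for infinitely many $n$,
$$0<s_n-s<8a_n,\qquad \frac{|x(s_n)-x(s)|}{s_n-s}\ge\frac{b_*}8 .$$
The corresponding blocks start at times in $(s,s_n)$, and $x=0$ at those times. So $x$, and hence $\gamma$, has no right derivative at $s$. ∎

## 7. Proof of Theorem B

In the smooth category the gates can be built into the coefficients, so we take $\xi=x$.

A block with parameter $\lambda\in(0,1)$ is now a spike of size $a=\exp(-1/\lambda)$ followed by a straight segment of length $5\lambda$. Place blocks as in Section 6, with $a_{n+1}\le a_n/2$ and $E\sum a_n\le1$. The proofs of properties 1 and 2 are unchanged. We construct a structure in which this control is minimizing.

**The structure.** Fix $\psi\in C_c^\infty(0,5)$ with $\psi=1$ on $[1,4]$. Fix a smooth $\vartheta$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. On the $n$-th segment $[y_n,y_n+5\lambda_n]$ put $t=(y-y_n)/\lambda_n$ and
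$$g(y)=a_n\psi(t),\qquad H_\mu(y)=-m_\mu a_n^{d_\mu}\vartheta'(t)/\lambda_n,\qquad V_\mu(y)=g(y)\,m_\mu a_n^{d_\mu}\vartheta(t).$$
Extend these functions by zero. They are $O(1)$, and they are smooth because $\sum_na_n\lambda_n^{-j}<\infty$ for every $j$.

Let $\mathsf D=\sum_{i<k}z_{i+1}\partial_{z_i}$, let $P$ be as in Lemma 3, and put
$$\Omega=\mathsf D^{k-3}\big(z_0\,\mathsf DP-2z_1P\big).$$
Then $\Omega$ equals $z_0^2x$ plus a polynomial in $z_0,\dots,z_{k-1}$. It vanishes along every spike, because $P=K(1-a^{-2})z_0^2$ on a spike of size $a$.

Choose distinct integers $n_\mu,n'_\mu,n_*\ge4N$, with $n_*$ the largest. Use the coordinates $y$, $z_i$, $u_\mu$, $W_\mu^{(i)}$ for $i<N$, $w_1$ and $w_2$. Their number does not depend on $S$. Put
$$W_\mu^{(N)}=g(y)u_\mu-V_\mu(y)+\Omega^{n'_\mu}.$$
Define a rank-two distribution by
$$
\begin{gathered}
dz_i=z_{i+1}\,dy,\qquad du_\mu=\big(\mu-H_\mu(y)+\Omega^{n_\mu}\big)dy,\qquad dW_\mu^{(i)}=W_\mu^{(i+1)}dy,\\
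dw_1=\Omega^2dy,\qquad dw_2=\Big(\sum_\mu(W_\mu^{(0)})^2+\Omega^{n_*}\Big)dy,
\end{gathered}
$$
with metric $dy^2+\varepsilon^2dx^2$. Along our curve, $\Omega$, all $W_\mu^{(i)}$, $w_1$ and $w_2$ vanish identically.

**The distribution is bracket-generating.** It is spanned by $X=\partial_x$ and a field $Y=\partial_y+\cdots$ with no $\partial_x$ component. Let $\mathcal N$ be the $C^\infty$-module generated by $X$, $Y$ and their iterated brackets. It is closed under brackets.

Up to sign, $\operatorname{ad}_Y^kX$ is a field $Z=\partial_{z_0}+\cdots$ whose other components lie along the $u,W,w$ coordinates. Its $w_2$-component does not depend on $w_2$, and all its other components depend only on $(y,z)$.

Each of the coordinates $w_2,W_\mu^{(N-1)},u_\mu,w_1$ has its own exponent $n\ge2$ of $\Omega$. We show by descending induction on $n$ that the corresponding coordinate field $\partial$ lies in $\mathcal N$. Modulo the coordinate fields with larger exponents,
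$$\operatorname{ad}_X^nY\equiv n!\,z_0^{2n}\,\partial,\qquad [Z,z_0^j\partial]\equiv jz_0^{j-1}\partial .$$
Hence $\partial\in\mathcal N$. Brackets with $Y$ then give all $\partial_{W_\mu^{(i)}}$ and all $\partial_{z_i}$, and $Y$ itself gives $\partial_y$.

**Minimality.** Consider a unit-speed horizontal curve with the same endpoints and length $T\le1$. It is the lift of a competitor, and all its coordinates are $O(1)$.

Since $\int\dot x^2ds\le2$, the function $\Omega$ is $\frac12$-Hölder along it with constant $O(1)$. As $w_1(T)=0$, Lemma 1 with $j=0$ gives $\Omega=O(r^{1/2})$. So the high powers of $\Omega$ above are $O(r^{2N})$. As $w_2(T)=0$, Lemma 1 then gives $W_\mu^{(0)}=O(\delta)$.

Call a block *large* if $a_n\ge\rho$. Then $\lambda_n\ge1/|\log\rho|\ge h$, so there are at most $1/h$ large blocks. The sizes of the other blocks sum to at most $2\rho$.

For each large block, the competitor crosses the $y$-intervals $\{1\le t\le2\}$ and $\{3\le t\le4\}$. By (1), all these crossings occur in the order of increasing $y$. On them $g=a_n$ and $H_\mu=0$. Lemma 4 applies with $\Psi=1/a_n$, taking $\tilde u_\mu=u_\mu-m_\mu a_n^{d_\mu}$ on the first and $\tilde u_\mu=u_\mu$ on the second. It gives times $s^\pm$ satisfying (17), with $a_n$ in place of $a(\lambda)$.

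Let $I$ run from the time $s^+$ of the preceding large block, or from $0$ if there is none, to the time $s^-$ of the present one. Then $|I|\ge h$. Only blocks that are not large contribute to $\int_IH_\mu(y)\,dy$, so this integral is $O(\rho^{d_\mu})$. Hence
$$\int_I\mu\,dy=m_\mu a_n^{d_\mu}+O(\rho^{d_\mu}).$$
Apply Lemma 3 on each such $I$, use (4) elsewhere, and sum. Since $\rho/h\le r$, we obtain
$$T-y(T)\ge\varepsilon^2e_\varepsilon\sum_{\text{all }n}a_n+\frac{|B|}{32}-C\varepsilon^2r .$$
The first term on the right is the excess $1-y(T)$ of our curve. Choosing $\varepsilon$ and $r$ as after (21) gives $T\ge1$. ∎
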